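\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\e}{\varepsilon}
\newcommand{\SG}{\mathrm{SG}}
\newcommand{\IP}{\mathrm{IP}}
\newcommand{\norm}[1]{\lVert #1\rVert}
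\newcommand{\nilbohr}[1]{$\mathrm{Nil}_{#1}$--$\mathrm{Bohr}_0$}

\begin{document}

\title[Polynomial recurrence along sums with gaps]{Polynomial multiple recurrence along sums with gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the polynomial Szemer\'edi theorem remains true when its parameter is restricted to a set of sums with gaps, in the sense of Host and Kra, with a bound on the gaps that depends only on the number of polynomials and their degree. This holds in every dimension and extends to nilpotent groups of transformations. For one polynomial of degree $d$ we obtain the optimal bound, which is $d$. The main tool is a transfer principle: an $\IP^*$ set of finite $\mathrm{VC}_d$-dimension is $\SG_{d+1}^*$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:INT}

Given a sequence $(n_i)_{i=1}^\infty$ and a finite non-empty set $\alpha\subseteq\NN$, write $n_\alpha=\sum_{i\in\alpha}n_i$. Let $\cS_k$ be the family of those $\alpha$ whose consecutive elements differ by at most $k$. Konieczny \cite[Theorem A]{Kon} proved that if $p$ is a real polynomial of degree $d$ with $p(0)=0$, then $p(n_\alpha)$ comes arbitrarily close to an integer as $\alpha$ ranges over $\cS_d$, whatever the positive integers $n_i$ may be. This is a recurrence theorem for rotations, and it has a counterpart for nilrotations \cite{Kon,CZ}. We show that the phenomenon is not confined to algebraic systems. Sums with bounded gaps give polynomial multiple recurrence in every measure preserving system.

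In combinatorial terms, our main result is the following.

\begin{maintheorem}\label{thm:A}
For all $\ell,d\geq1$ there is an integer $k=k(\ell,d)$ with the following property. Let $m\geq 1$, let $E\subseteq\ZZ^m$ have positive upper Banach density, and let $p_1,\dots,p_\ell\in\ZZ[x]^m$ have degree at most $d$ and vanish at $0$. Then for every sequence $(n_i)$ of positive integers there are $\alpha\in\cS_k$ and $x\in\ZZ^m$ such that
\[
x,\ x+p_1(n_\alpha),\ \dots,\ x+p_\ell(n_\alpha)\in E .
\]
\end{maintheorem}

The point is that $k$ does not depend on the density of $E$ or on the sequence $(n_i)$. In particular, the polynomial van der Waerden theorem holds with a bound on the gaps that is independent of the number of colours. Theorem \ref{thm:A-strong} gives the corresponding statement for polynomials in several variables and for nilpotent groups of transformations.

For a single polynomial we determine the optimal bound. It is the same as for rotations.

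\begin{maintheorem}\label{thm:B}
Let $T$ be a measure preserving action of $\ZZ^m$ on a probability space $(X,\mu)$, and let $p\in\ZZ[x]^m$ have degree $d\geq 1$ and vanish at $0$. For every measurable set $A$, every $\e>0$ and every sequence $(n_i)$ of positive integers, there is $\alpha\in\cS_d$ such that
\[
\mu\bigl(A\cap T^{p(n_\alpha)}A\bigr)>\mu(A)^2-\e .
\]
\end{maintheorem}

Thus the Furstenberg--S\'ark\"ozy theorem on square differences holds along sums with gaps at most $2$. For $\ell\geq2$ our value of $k(\ell,d)$ is computable but in general very large, and we do not determine the optimal one. We show in Section \ref{sec:MAIN:ex} that it is at least $\ell d$, and that it can be larger than this.

\subsection{SG sets and Nil--Bohr sets}

Put $\SG_k(n_i)=\{n_\alpha:\alpha\in\cS_k\}$. A set $R\subseteq\NN$ is $\SG_k^*$ if it meets $\SG_k(n_i)$ for every sequence $(n_i)$ of positive integers. It is $\IP^*$ if the same holds with no restriction on the gaps, so that $\SG_1^*\subseteq\SG_2^*\subseteq\dots\subseteq\IP^*$. A \nilbohr{d} set is one that contains the return times of a point to a neighbourhood of itself in a $d$-step nilsystem.

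Host and Kra \cite[Theorem 2.10]{HK11} proved that an $\SG_d^*$ set contains the intersection of a \nilbohr{d} set with a union of arbitrarily long intervals, and they asked whether every \nilbohr{d} set is $\SG_d^*$. Konieczny \cite{Kon} showed that such sets are $\SG_{4d}^*$. Cao and Zhao \cite{CZ} answered the question in full, and their proof covers distal systems whose Ellis group has a closed central filtration of length $d$.

\subsection{Multiple recurrence}

The polynomial Szemer\'edi theorem is due to Bergelson and Leibman \cite{BL}, and its nilpotent version to Leibman \cite{Lei}. The corresponding sets of return times are $\IP^*$, by the theorems of Bergelson, Furstenberg and McCutcheon \cite{BFM} for one polynomial, of Bergelson and McCutcheon \cite{BM} for commuting transformations, and of Zorin-Kranich \cite{ZK} for nilpotent groups. We use these theorems, and replace $\IP^*$ by $\SG_k^*$ in their conclusions. No such improvement is possible with iterated difference sets in place of sums with gaps, unless all the polynomials are odd \cite{BZ}.

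Our results do not follow from those on Nil--Bohr sets. Structure theorems such as \cite{BHK} relate return times to nilsystems only up to an exceptional set of density zero. The examples of K\v r\'i\v z \cite{Kri} and Alweiss \cite{Alw} show that exceptional sets do occur, and $\SG_k(n_i)$ has density zero as soon as $(n_i)$ grows quickly. We therefore need information about correlation sequences that is valid on arbitrarily sparse sets.

\subsection{Dependent functions}

That information is supplied by the following notion. Let $\Lambda$ be an abelian group. A \emph{$d$-grid of size $N$} in $\Lambda$ is a map $\xi\colon[N]^d\to\Lambda$ of the form $\xi(\bi)=\xi_1(i_1)+\dots+\xi_d(i_d)$.

\begin{definition}\label{def:dep}
A bounded function $c\colon\Lambda\to\RR$ \emph{shatters} $\xi$ at levels $t_0<t_1$ if for every $S\subseteq[N]^d$ there is $y\in\Lambda$ with
\[
c(y+\xi(\bi))\geq t_1\quad(\bi\in S),\qquad c(y+\xi(\bi))\leq t_0\quad(\bi\notin S).
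\]
It is \emph{$d$-dependent} if there are no levels $t_0<t_1$ at which it shatters $d$-grids of every size.
\end{definition}

This is Shelah's $d$-dependence, also known as finite $\mathrm{VC}_d$-dimension, applied to $c(x_0+\dots+x_d)$. See \cite{She,CPT}, and \cite{CT} for real-valued functions.

\begin{maintheorem}\label{thm:C}
If $R\subseteq\NN$ is $\IP^*$ and its indicator function is $d$-dependent on $\ZZ$, then $R$ is $\SG_{d+1}^*$.
\end{maintheorem}

The strong version of this result, Theorem \ref{thm:C-strong}, gives an ultrafilter on $\SG_{d+1}(n_i)$ which no $d$-dependent function can distinguish from an idempotent. Theorem \ref{thm:A} follows because polynomial correlation sequences are dependent. We prove this in Section \ref{sec:DEP} by Bergelson's PET induction \cite{Ber}, in the form used in \cite{ZK}.

The construction in Section \ref{sec:CUBE} has several sources. Splitting the indices into residue classes and taking ultrafilter limits in the endpoints is done in \cite{Kon}. Encoding sets in $\cS_k$ as paths in a cube, and passing to a compact semigroup of loops, is done in \cite{CZ}. There the loops are mapped into a nilpotent group. We have no such group, and we use instead a form of the corner completion of Host and Kra \cite{HK05} that works for ultrafilters. Its link with dependence, Lemma \ref{lem:corner}, is inspired by the use of group products to compute conjunctions in complexity theory \cite{Bar,RTT}. For one polynomial of degree $d$ this method gives gaps $d+1$. A separate positivity argument in Section \ref{sec:ONE} brings the bound down to $d$.

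\subsection*{Notation}
We write $\NN=\{1,2,\dots\}$, $[N]=\{1,\dots,N\}$ and $\TT=\RR/\ZZ$. The distance from $t\in\RR$ to $\ZZ$ is $\norm{t}_{\TT}$. The symbol $\EE$ denotes an average.

\section{Ultrafilters}\label{sec:UF}

Our reference for this section is \cite{HS}. Let $\beta\Lambda$ be the compact space of ultrafilters on an abelian group $\Lambda$, and let $\delta_x$ be the principal ultrafilter at $x$. If $c$ maps $\Lambda$ to a compact Hausdorff space, we write $c(u)=\lim_{x\to u}c(x)$ for its continuous extension to $\beta\Lambda$. Addition extends to an associative operation on $\beta\Lambda$. It is not commutative and we write it multiplicatively:
\[
c(uv)=\lim_{x\to u}\lim_{y\to v}c(x+y).
\]
Equivalently, $B\in uv$ if and only if $\{x:B-x\in v\}\in u$. The identity is $\delta_0$, and the maps $u\mapsto\delta_xuv$ are continuous. A homomorphism $\Lambda\to\Lambda'$ extends to a continuous homomorphism $\beta\Lambda\to\beta\Lambda'$, for which we use the same symbol. Every non-empty closed subsemigroup $\cL$ contains an idempotent, and even an idempotent $e$ for which $e\cL e$ is a group \cite[Chapters 1--2]{HS}.

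We pass between idempotents and finite sums by the Galvin--Glazer argument.

\begin{lemma}\label{lem:GG}
Let $f\in\beta\Lambda$ be idempotent and let $B_1,B_2,\dots\in f$. There is a sequence $(m_i)$ in $\Lambda$ with $m_\alpha\in B_{\min\alpha}$ for all $\alpha$. In particular, if $c$ maps $\Lambda$ to a compact metric space, one can arrange that $c(m_\alpha)\to c(f)$ as $\min\alpha\to\infty$.
\end{lemma}

\begin{proof}
The set $B_j^\star=\{x\in B_j:B_j-x\in f\}$ belongs to $f$, and so does $B_j^\star-x$ for each $x\in B_j^\star$ \cite[Lemma 4.14]{HS}. Choose $m_j$ inductively in the intersection of $B_j^\star$ with the sets $B^\star_{\min\alpha}-m_\alpha$, where $\emptyset\neq\alpha\subseteq[j-1]$.
\end{proof}

\section{Correlation sequences}\label{sec:DEP}

\subsection{A criterion for dependence}

The box norm of $\sigma\colon[N]^d\to\mathbb C$ is given by
\[
\norm{\sigma}_{\square}^{2^d}=\EE_{\bi^0,\bi^1\in[N]^d}\prod_{\omega\in\{0,1\}^d}\mathcal C^{|\omega|}\sigma(i_1^{\omega_1},\dots,i_d^{\omega_d}),
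\]
where $\mathcal C$ is complex conjugation. If $|u_j|\leq1$ and $u_j$ does not depend on $i_j$, then $d$ applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:box}
|\EE\,\sigma u_1\cdots u_d|\leq\norm{\sigma}_\square .
\end{equation}
Suppose that $|u|\leq 1$ and that the values of $\sigma$ are independent uniform signs. Only the terms with $i_j^0=i_j^1$ for some $j$ contribute to the mean of $\norm{\sigma u}_\square^{2^d}$. Hence
\begin{equation}\label{eq:random}
\EE_\sigma\norm{\sigma u}_\square\leq(d/N)^{2^{-d}} .
\end{equation}

\begin{lemma}\label{lem:criterion}
Let $c\colon\Lambda\to\RR$ be bounded. Suppose that, for random signs $\sigma$,
\[
\EE_\sigma\sup_{y\in\Lambda}\bigl|\EE_{\bi}\,\sigma(\bi)c(y+\xi(\bi))\bigr|\longrightarrow0\qquad(N\to\infty)
\]
uniformly over $d$-grids $\xi$ of size $N$. Then $c$ is $d$-dependent.
\end{lemma}

\begin{proof}
Suppose that $c$ shatters $\xi$ at levels $t_0<t_1$. For each $\sigma$, the choice $S=\{\sigma=1\}$ gives $y$ with
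\[
\EE_\bi\,\sigma(\bi)c(y+\xi(\bi))\geq\frac{t_1-t_0}2+\frac{t_1+t_0}2\,\EE_\bi\,\sigma(\bi).
\]
The mean of the right-hand side over $\sigma$ is $(t_1-t_0)/2$, so $N$ is bounded.
\end{proof}

\subsection{Polynomial phases}

A map $\phi\colon\Lambda\to\TT$ has \emph{degree at most $d$} if all its differences of order $d+1$ vanish.

\begin{lemma}\label{lem:phases}
Let $\tau$ be a finite complex measure, and let $\phi_\theta\colon\Lambda\to\TT$ be maps of degree at most $d$ depending measurably on $\theta$, where $d\geq1$. Then the function $c(x)=\operatorname{Re}\int\exp(2\pi i\phi_\theta(x))\,d\tau(\theta)$ is $d$-dependent.
\end{lemma}

\begin{proof}
The map $\psi(x)=\phi_\theta(y+x)-\phi_\theta(x)$ has degree at most $d-1$. The vanishing of its $d$-th difference at $0$ expresses $\psi(x_1+\dots+x_d)$ as a sum of functions, each of which omits a variable. Put $u_\theta(\bi)=\exp(2\pi i\phi_\theta(\xi(\bi)))$. By \eqref{eq:box},
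\[
\bigl|\EE_{\bi}\,\sigma(\bi)c(y+\xi(\bi))\bigr|\leq\int\norm{\sigma u_\theta}_\square\,d|\tau|(\theta)
\]
for every $y$. Now apply \eqref{eq:random} and Lemma \ref{lem:criterion}.
\end{proof}

\subsection{Polynomial maps to nilpotent groups}

Let $G=G_0=G_1\supseteq G_2\supseteq\dots$ be a filtration of length at most $s$, meaning that $[G_i,G_j]\subseteq G_{i+j}$ and $G_{s+1}=\{1\}$. Polynomial maps with respect to $G_{\bullet+l}$ are defined by downward induction on $l$. For $l>s$ the only one is the constant $1$. For $l\leq s$ they are the maps $g\colon\Lambda\to G_l$ such that $x\mapsto g(x)^{-1}g(x+y)$ is polynomial with respect to $G_{\bullet+l+1}$ for every $y$. By the Lazard--Leibman theorem they form a group under pointwise multiplication; see \cite[Section 2]{ZK}.

Let $\cP_l$ be the subgroup of those $g$ with $g(0)=1$. Then $\cP_0\supseteq\dots\supseteq\cP_s=\{1\}$. Writing $g^{(y)}(x)=g(x+y)g(y)^{-1}$, we have
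\begin{equation}\label{eq:shift}
g\in\cP_l\ \Longrightarrow\ g^{(y)}\in g\cP_{l+1}.
\end{equation}
Indeed, $g^{-1}g^{(y)}$ is the product of $x\mapsto g(x)^{-1}g(x+y)$ and the inverse of the value of this map at $0$.

Suppose now that $G$ acts on a probability space $(X,\mu)$ by measure preserving transformations, and put $U_gF=F\circ g^{-1}$.

\begin{proposition}\label{prop:PET}
There is a computable $D=D(\ell,s)\geq 1$ such that, for all $g_1,\dots,g_\ell\in\cP_0$ and all measurable $F_0,\dots,F_\ell\colon X\to[-1,1]$, the function
\[
c(x)=\int F_0\cdot U_{g_1(x)}F_1\cdots U_{g_\ell(x)}F_\ell\,d\mu
\]
is $D$-dependent.
\end{proposition}

\begin{proof}
Since $U_{g(x+y)}F=U_{g^{(y)}(x)}(U_{g(y)}F)$, the translates of $c$ have the same form as $c$. By \eqref{eq:random} and Lemma \ref{lem:criterion}, it is therefore enough to prove that
\begin{equation}\label{eq:PET}
\Bigl\lVert\EE_{\bi\in[N]^L}\,\sigma(\bi)\prod_{j=1}^\ell U_{g_j(\xi(\bi))}F_j\Bigr\rVert_{L^2(\mu)}\leq\norm{\sigma}_\square
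\end{equation}
for all $L$-grids $\xi$ and all real $\sigma$, once $L$ is large in terms of $\ell$ and $s$.

Say that $g$ has \emph{level} $l$ if $g\in\cP_l\setminus\cP_{l+1}$. The \emph{weight} of $(g_j)$ is $w=(w_0,\dots,w_{s-1})$, where $w_l$ is the number of distinct cosets $g_j\cP_{l+1}$ with $g_j$ of level $l$. Weights are well ordered lexicographically, so we may define $L(0,\ell)=1$ and
\[
L(w,\ell)=1+\max\Bigl\{L(w',2\ell):w'<w,\ \sum\nolimits_l w'_l\leq2\ell\Bigr\}\qquad(w\neq0).
\]
We prove \eqref{eq:PET} for families of at most $\ell$ maps and for $L\geq L(w,\ell)$, by induction on $w$. We can then take $D$ to be the largest $L(w,\ell)$ with $\sum_lw_l\leq\ell$.

Factors with $g_j=1$ do not depend on $\bi$ and may be discarded. If $w=0$ this leaves $|\EE\sigma|$, and we use \eqref{eq:box}. Otherwise, suppose that $g_1$ has the largest level $l$ among the remaining maps. For $y,y'\in\Lambda$ consider the family
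\begin{equation}\label{eq:family}
g_1^{-1}g_j^{(y)},\qquad g_1^{-1}g_j^{(y')}.
\end{equation}
If $g_j$ has level $l'$, then by \eqref{eq:shift} these two maps lie in the coset $g_1^{-1}g_j\cP_{l'+1}\subseteq\cP_{l'}$, which depends only on $g_j\cP_{l'+1}$. This coset is non-trivial if $l'<l$, and it is trivial if $j=1$. So $w_0,\dots,w_{l-1}$ do not increase and $w_l$ decreases. Hence \eqref{eq:family} has weight less than $w$.

Write $\bi=(i,\bi')$ and $x=\xi_2(i_2)+\dots+\xi_L(i_L)$. By the Cauchy--Schwarz inequality in $\bi'$, the square of the left-hand side of \eqref{eq:PET} is at most
\[
\EE_{i,\tilde\imath}\ \EE_{\bi'}\,\sigma(i,\bi')\sigma(\tilde\imath,\bi')\int\prod_jU_{g_j(x+\xi_1(i))}F_j\cdot U_{g_j(x+\xi_1(\tilde\imath))}F_j\,d\mu .
\]
Apply $U_{g_1(x)}^{-1}$ to the integrand. For fixed $i,\tilde\imath$ we obtain the integral of an average as in \eqref{eq:PET}, taken over an $(L-1)$-grid, for the family \eqref{eq:family} with $y=\xi_1(i)$ and $y'=\xi_1(\tilde\imath)$. By the inductive hypothesis and H\"older's inequality, the whole expression is at most
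\[
\EE_{i,\tilde\imath}\,\norm{\sigma(i,\cdot)\sigma(\tilde\imath,\cdot)}_\square\leq\norm{\sigma}_\square^2.\qedhere
\]
\end{proof}

\section{Loops and cubes}\label{sec:CUBE}

Throughout this section we fix an abelian group $\Lambda$, a sequence $(n_i)$ in $\Lambda$ and an integer $k\geq2$. Let $\cI$ be the set of ultrafilters that contain $\{n_\alpha:\min\alpha>T\}$ for every $T$. It is a closed subsemigroup of $\beta\Lambda$. Let $\cI_k\subseteq\cI$ be the set of ultrafilters that contain $\{n_\alpha:\alpha\in\cS_k,\ \min\alpha>T\}$ for every $T$.

\subsection{Loops}

Write the indices as $kt+j$ with $t\geq0$ and $j\in[k]$. We think of $t$ as time and of $j$ as one of $k$ tracks. Fix a non-principal ultrafilter $\mathfrak u$ on $\NN$, and put
\[
s_j(t)=\sum_{0\leq v<t}n_{kv+j},\qquad a_j=\lim_{t\to\mathfrak u}\delta_{-s_j(t)},\qquad b_j=\lim_{t\to\mathfrak u}\delta_{s_j(t)} .
\]
The sum along track $j$ over the time interval $[t,t')$ is $-s_j(t)+s_j(t')$. Thus $a_j$ opens the track and $b_j$ closes it. We abbreviate $a=a_1$ and $b=b_1$. For $J\subseteq[k]$ we write $a_J=\prod_{j\in J}a_j$ and $b_J=\prod_{j\in J}b_j$, with the factors in increasing order.

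A \emph{loop} is a sequence $\gamma=(\gamma_t)_{t\geq0}$ of subsets of $[k]$ such that $\gamma_t\cap\gamma_{t+1}\neq\emptyset$ for all $t$, and $\gamma_t=\{1\}$ for all large $t$. Its \emph{value} is the finite sum
\[
\sum_{t\geq0}\Bigl(\sum_{j\in\gamma_t}n_{kt+j}-n_{kt+1}\Bigr).
\]
Let $D_T$ be the set of values of the loops with $\gamma_t=\{1\}$ for all $t\leq T$, and let
\[
\cL=\{u\in\beta\Lambda:D_T\in u\text{ for all }T\}.
\]
If $x\in D_T$, then concatenating loops shows that $x+D_{T'}\subseteq D_T$ for large $T'$. Hence $\cL$ is a closed subsemigroup of $\beta\Lambda$. It contains $\delta_0$.

\begin{lemma}\label{lem:loops}
\textup{(i)} If $u\in\cL$ then $aub\in\cI_k$.

\textup{(ii)} If $\emptyset\neq J\subseteq\{2,\dots,k\}$, then $a_Jb_J$ and $a_J\,ba\,b_J$ belong to $\cL$.
\end{lemma}

\begin{proof}
(i) Let $x\in D_t$ be the value of a loop $\gamma$ that equals $\{1\}$ up to time $t$. For large $t'$ we have $-s_1(t)+x+s_1(t')=n_\alpha$, where
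\[
\alpha=\{kv+j:t\leq v<t',\ j\in\gamma_v\}.
\]
Here $\min\alpha>kt$, and $\alpha\in\cS_k$ because consecutive sets $\gamma_v$ intersect. Now let $t'\to\mathfrak u$, then $x\to u$, and then $t\to\mathfrak u$.

(ii) Take times satisfying $T<t_j<t<t'<t'_j$ for all $j\in J$. Let track $j\in J$ be present exactly during $[t_j,t'_j)$, and let track $1$ be present always. This is a loop, so $x=\sum_{j\in J}(s_j(t_j')-s_j(t_j))$ lies in $D_T$. If track $1$ is removed during $[t,t')$ we still have a loop, because the tracks in $J$ are present throughout $[t-1,t']$. So $x+s_1(t)-s_1(t')\in D_T$ as well. The claim follows on taking iterated limits along $\mathfrak u$.
\end{proof}

The product $ba$ by itself leaves no track open for a long time, and it need not lie in $\cL$. This is what prevents $a\cL b$ from being a semigroup. We will show that its effect on dependent functions can be cancelled by an element of $\cL$.

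From now on, $e\in\cL$ is a fixed idempotent such that $H=e\cL e$ is a group.

\subsection{Cubes}

For $x=(x_0,\dots,x_k)\in\Lambda^{k+1}$ and $\omega\subseteq[k]$ put
\[
\pi_\omega(x)=x_0+\sum_{j\in\omega}x_j .
\]
We regard $Y\in\beta(\Lambda^{k+1})$ as a cube with vertices $\pi_\omega Y\in\beta\Lambda$, and we call $\pi_{[k]}Y$ its \emph{corner}. Let $\iota_j\colon\Lambda\to\Lambda^{k+1}$ be the inclusion of the $j$-th coordinate. For $\tau\subseteq[k]$, let $\rho_\tau$ be the endomorphism of $\Lambda^{k+1}$ that sets the coordinates in $[k]\setminus\tau$ to zero, so that $\pi_\omega\rho_\tau=\pi_{\omega\cap\tau}$.

The homomorphism $\iota'_j=\iota_0-\iota_j$ has the property that $\pi_\omega\iota_j'$ is zero if $j\in\omega$ and is the identity otherwise. Define
\begin{equation}\label{eq:X}
\hat e=\iota_0(e),\qquad \Xi=\iota'_2(a_2)\cdots\iota'_k(a_k)\;\iota_1(ba)\;\iota'_2(b_2)\cdots\iota'_k(b_k).
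\end{equation}
With $J=\{2,\dots,k\}\setminus\omega$, the vertex $\pi_\omega\Xi$ equals $a_J\,ba\,b_J$ if $1\in\omega$, and $a_Jb_J$ otherwise. By Lemma \ref{lem:loops},
\begin{equation}\label{eq:vertices}
\pi_\omega\Xi\in\cL\quad(\omega\neq[k]),\qquad\pi_{[k]}\Xi=ba .
\end{equation}
Let $\cK$ be the smallest closed subsemigroup of $\beta(\Lambda^{k+1})$ that contains $\hat e$ and all $\rho_\tau\Xi$ with $\tau\neq[k]$.

\begin{proposition}\label{prop:cube}
There are $Y\in\cK\,\Xi\,\hat e$ and $h\in H$ such that
\[
\pi_\omega Y=e\quad(\omega\neq[k]),\qquad\pi_{[k]}Y=h\,ba\,e .
\]
\end{proposition}

\begin{proof}
We have $\pi_\omega\cK\subseteq\cL$ and $\rho_\omega\cK\subseteq\cK$ for every $\omega\subseteq[k]$. Indeed, $\pi_\omega^{-1}\cL$ and $\rho_\omega^{-1}\cK$ are closed subsemigroups, and they contain the generators of $\cK$ by \eqref{eq:vertices}. In particular, every vertex of an element of $\hat e\cK\hat e$ lies in $H$.

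We claim that for every $Z\in\hat e\cK\hat e$ there is $Z'\in\hat e\cK\hat e$ such that $\pi_\omega Z'$ is the inverse of $\pi_\omega Z$ in $H$ for all $\omega$. The semigroup $\cK Z$ is closed, so it contains an idempotent $Z''Z$ with $Z''\in\cK$. Its vertex $u=\pi_\omega(Z''Z)$ is an idempotent of $\cL$ with $ue=u$. Hence $eu$ is an idempotent of the group $H$, that is, $eu=e$. So $Z'=\hat eZ''\hat e$ has the required property.

Start with $Y=\hat e\,\Xi\,\hat e$, and treat the proper subsets $\tau$ of $[k]$ in order of non-decreasing size. At each stage we will have $Y=W\,\Xi\,\hat e$ with $W\in\hat e\cK\hat e$, and $\pi_\omega Y=e$ for the sets $\omega$ already treated. To treat $\tau$, note that $Z=\rho_\tau Y$ lies in $\hat e\cK\hat e$, and replace $Y$ by $Z'Y$. Since $\pi_\tau Z=\pi_\tau Y$, the vertex at $\tau$ becomes $e$. If $\omega$ was treated earlier, then $\omega\cap\tau$ is a proper subset of $\tau$, so $\pi_\omega Z=\pi_{\omega\cap\tau}Y=e$. Thus $\pi_\omega Z'=e$ and the vertex at $\omega$ is unchanged. At the end, put $h=\pi_{[k]}W$.
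\end{proof}

\subsection{Corners and dependence}

For $u,u'\in\beta\Lambda$, write $u\equiv u'$ if
\[
c(\delta_xuv)=c(\delta_xu'v)
\]
for all $x\in\Lambda$, all $v\in\beta\Lambda$ and all $(k-1)$-dependent $c$. The equivalence classes are closed. Taking limits in $x$, we may replace $\delta_x$ by any ultrafilter. Hence $\equiv$ is preserved by multiplication on either side.

\begin{lemma}\label{lem:corner}
Suppose that $Y\in\beta(\Lambda^{k+1})$ satisfies $\pi_\omega Y=e$ for all $\omega\neq[k]$, and that its corner $z$ satisfies $ez=ze=z$. Then $z\equiv e$.
\end{lemma}

\begin{proof}
Put $d=k-1$, and suppose that $c(\delta_xzv)\neq c(\delta_xev)$ for some bounded $c$. Let $\eta$ be one third of the distance between these two numbers. We show that $c$ is not $d$-dependent.

Fix $N$ and a linear order on $[N]^d$. Given $\bi\in[N]^d$ and $S\subseteq[N]^d$, define for each $\bj\in[N]^d$ a set $\omega(\bj)\subseteq[k]$. It contains $l\in[d]$ when $j_l=i_l$, and it contains $k$ when $\bj\in S$. Thus $\omega(\bj)=[k]$ exactly when $\bj=\bi\in S$. Consequently, the ordered product of the corresponding vertices is
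\[
\prod_{\bj}\pi_{\omega(\bj)}Y=\begin{cases}z,&\bi\in S,\\ e,&\bi\notin S.\end{cases}
\]
Introduce variables $x^{\bj}\in\Lambda^{k+1}$ and $y\in\Lambda$, and consider
\begin{equation}\label{eq:value}
c\Bigl(x+\sum_\bj\pi_{\omega(\bj)}(x^{\bj})+y\Bigr).
\end{equation}
Take the iterated limit in which each $x^\bj$ tends to $Y$, in the chosen order, and $y\to v$ is innermost. The result is $c(\delta_xzv)$ if $\bi\in S$, and $c(\delta_xev)$ otherwise. This iterated limit is the limit along a single ultrafilter on tuples, which does not depend on $(\bi,S)$. As there are finitely many pairs $(\bi,S)$, one tuple makes \eqref{eq:value} lie within $\eta$ of its limit for all of them.

For this tuple, the argument of $c$ in \eqref{eq:value} equals $y_S+\xi_1(i_1)+\dots+\xi_d(i_d)$, where
\[
y_S=x+y+\sum_{\bj}x_0^{\bj}+\sum_{\bj\in S}x_k^{\bj},\qquad\xi_l(i)=\sum_{\bj:\,j_l=i}x_l^{\bj}.
\]
Replacing each $S$ by its complement if necessary, we see that $c$ shatters a $d$-grid of size $N$, at levels that do not depend on $N$.
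\end{proof}

\begin{remark}
The lemma holds for any idempotent $e$, and it explains why nilpotency appears. Let $h_1,\dots,h_k$ lie in a subgroup of $\beta\Lambda$ with identity $e$. In the iterated commutator of $h_1,\dots,h_k$, replace each letter $h_j^{\pm1}$ by $\iota_0(e)\iota_j(h_j^{\pm1})$. The resulting cube has the commutator as its corner and $e$ at all other vertices. So every subgroup of $\beta\Lambda$ is $(k-1)$-step nilpotent modulo $\equiv$.
\end{remark}

\section{Main results}\label{sec:MAIN}

\subsection{The transfer principle}

\begin{theorem}[\ref{thm:C}, strong version]\label{thm:C-strong}
Let $(n_i)$ be a sequence in an abelian group $\Lambda$, and let $k\geq2$. There are $q\in\cI_k$ and an idempotent $f\in\cI$ with $q\equiv f$. In particular, $c(q)=c(f)$ for every $(k-1)$-dependent function $c$.
\end{theorem}

\begin{proof}
Take $Y$ and $h$ from Proposition \ref{prop:cube}, and put
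\begin{equation}\label{eq:q}
z=h\,ba\,e,\qquad r=hb,\qquad q=ar .
\end{equation}
Then $q\in\cI_k$ by Lemma \ref{lem:loops}, and $z\equiv e$ by Lemma \ref{lem:corner}. Since $er=r$,
\begin{equation}\label{eq:relations}
rq=h\,ba\,r=zr\equiv r,\qquad q^2=azr\equiv q .
\end{equation}
It follows that $\{u\in\cI:u\equiv q\}$ is a non-empty closed subsemigroup. Let $f$ be an idempotent in it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Given positive integers $n_i$, apply Theorem \ref{thm:C-strong} with $k=d+1$. We have $\NN\in f$, and $\NN\setminus R\notin f$ by Lemma \ref{lem:GG}. So $R\in f$, and therefore $R\in q$. Since $\SG_{d+1}(n_i)\in q$, the two sets meet.
\end{proof}

\subsection{Multiple recurrence}

Let $T_1,\dots,T_m$ be invertible measure preserving transformations of a probability space $(X,\mu)$ that generate a nilpotent group $G$ of class at most $s$. Let $p_{ij}\in\ZZ[x_1,\dots,x_t]$ have degree at most $d$ and vanish at $0$. For a set $A$ with $\mu(A)>0$ and for $n\in\ZZ^t$, put
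\begin{equation}\label{eq:c}
g_j(n)=T_1^{p_{1j}(n)}\cdots T_m^{p_{mj}(n)},\qquad c(n)=\mu\bigl(A\cap g_1(n)A\cap\dots\cap g_\ell(n)A\bigr).
\end{equation}

We use the $\IP$ polynomial Szemer\'edi theorem in the following form. The main theorem of \cite{ZK} gives a sub-$\IP$-ring along which $c(m_\alpha)$ has a positive $\IP$-limit. For commuting transformations this is the main theorem of \cite{BM}.

\begin{theorem}[Bergelson--McCutcheon, Zorin-Kranich]\label{thm:IP}
Let $c$ be as in \eqref{eq:c}. For every sequence $(m_i)$ in $\ZZ^t$ we have $\limsup_{\min\alpha\to\infty}c(m_\alpha)>0$.
\end{theorem}

\begin{theorem}[\ref{thm:A}, strong version]\label{thm:A-strong}
For all $\ell,d,s\geq1$ there is a computable $k$ such that, for every $c$ as in \eqref{eq:c} and every sequence $(n_i)$ in $\ZZ^t$,
\[
\limsup_{\alpha\in\cS_k,\ \min\alpha\to\infty}c(n_\alpha)>0 .
\]
\end{theorem}

\begin{proof}
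For $i\geq 1$, let $G_i$ be the $\lceil i/d\rceil$-th term of the lower central series of $G$. This is a filtration of length at most $ds$. Each map $n\mapsto T_i^{p_{ij}(n)}$ lies in $\cP_0$, and hence so does each $g_j$. By Proposition \ref{prop:PET}, $c$ is $(k-1)$-dependent for $k=D(\ell,ds)+1$.

Take $q$ and $f$ from Theorem \ref{thm:C-strong}. By Lemma \ref{lem:GG} there is a sequence $(m_i)$ with $c(m_\alpha)\to c(f)$ as $\min\alpha\to\infty$, so $c(f)>0$ by Theorem \ref{thm:IP}. Hence $c(q)>0$. This suffices, because $q\in\cI_k$.
\end{proof}

Theorem \ref{thm:A} follows from the case $s=t=1$ by Furstenberg's correspondence principle \cite{Fur}.

\subsection{Counterexamples}\label{sec:MAIN:ex}

Lower bounds on the gaps come from the following consequence of the theorem of Host and Kra.

\begin{lemma}\label{lem:lower}
If $\theta$ is irrational and $D\geq2$, then $\{n\in\NN:\norm{\theta n^D}_\TT<1/4\}$ is not $\SG_{D-1}^*$.
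\end{lemma}

\begin{proof}
Suppose otherwise. By \cite[Theorem 2.10]{HK11}, the set contains $B\cap I$ for a fixed \nilbohr{D-1} set $B$ and for arbitrarily long intervals $I$. Choose a non-negative Lipschitz $(D-1)$-step nilsequence $F$ that is supported on $B$ and whose averages over long intervals are bounded away from $0$. For $j\neq0$, the $U^D$ norm of $\exp(2\pi ij\theta n^D)$ on $I$ tends to $0$ as $|I|\to\infty$. So does its correlation with $F$, by \cite[Corollary 11.6]{GT}. Thus $\theta n^D$, for $n\in I$ weighted by $F(n)$, becomes equidistributed in $\TT$. This is a contradiction.
\end{proof}

\begin{example}
Take $p_j(n)=jn^d$ and $E=\{x\in\ZZ:\norm{\theta x^\ell}_\TT<2^{-\ell-2}\}$, with $\theta$ irrational. If $x+jn^d\in E$ for $0\leq j\leq\ell$, then taking the $\ell$-th difference gives $\norm{\ell!\,\theta n^{\ell d}}_\TT<1/4$. Hence Theorem \ref{thm:A} requires $k\geq\ell d$. The case $\ell=1$ shows that the bound in Theorem \ref{thm:B} is optimal.
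\end{example}

\begin{example}
The value $k=\ell d$ is not enough when $\ell=d=2$. The Taylor coefficients of $\exp(z-z^2/2)$ at $z^2$ and $z^5$ are $0$ and $1/20$. So, with $\zeta=\exp(2\pi i/3)$,
\[
\sum_{j=0}^2\zeta^j\exp\bigl(\zeta^jz-\zeta^{2j}z^2/2\bigr)=\tfrac3{20}z^5+O(z^8).
\]
After dividing by $\frac{3}{20}\exp(z-z^2/2)$, we obtain complex constants with
\[
c_0+c_1\exp(u_1z+v_1z^2)+c_2\exp(u_2z+v_2z^2)=z^5+O(z^6).
\]
For $x\in\ZZ^4$, let $Q_j(x)$ be the real part of the coefficient of $z^5$ in
\[
c_j\exp\bigl((u_1x_1+u_2x_3)z+(v_1x_2+v_2x_4)z^2\bigr).
\]
For $p_1(n)=(n,n^2,0,0)$ and $p_2(n)=(0,0,n,n^2)$ we then have
\[
Q_0(x)+Q_1(x+p_1(n))+Q_2(x+p_2(n))=n^5 .
\]
The $Q_j$ are real polynomials vanishing at $0$, so the set $E$ of those $x$ with $\norm{\theta Q_j(x)}_\TT<1/12$ for all $j$ is syndetic. If $x,\,x+p_1(n),\,x+p_2(n)\in E$, then $\norm{\theta n^5}_\TT<1/4$. Taking $\theta$ irrational, we conclude that $k(2,2)\geq5$.
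\end{example}

\begin{example}
The last assertion of Theorem \ref{thm:C-strong} fails for $k$-dependent functions. Let $(n_i)$ be a basis of a free abelian group, with coordinates $x_i$. Put
\[
Q_t(x)=1-\prod_{j=1}^k(1-x_{kt+j}),\qquad c(x)=\prod_{t\geq0}\cos\Bigl(\frac\pi3\bigl(Q_{t+1}(x)-Q_t(x)\bigr)\Bigr).
\]
Then $c$ is an average of polynomial phases of degree at most $k$, so it is $k$-dependent. If $\alpha\in\cS_k$ and $\min\alpha>k$, then $t\mapsto Q_t(n_\alpha)$ is the indicator function of an interval that does not contain $0$. Hence $c=1/4$ on $\cI_k$. On the other hand, $c(uv)=c(u)c(v)$ for $u,v\in\cI$, so $c(f)\in\{0,1\}$ for every idempotent $f\in\cI$.
\end{example}

\section{A single polynomial}\label{sec:ONE}

In this section $\Lambda=\ZZ$ and the $n_i$ are positive. The last example suggests that with gaps $d$ we cannot expect an ultrafilter that acts as an idempotent on polynomials of degree $d$. We show that the ultrafilter \eqref{eq:q} acts on them as a positive operator, which is enough.

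Let $\nu$ be a finite measure on $\TT^m$, and put $\chi_y(\theta)=\exp(2\pi i\,y\cdot\theta)$ for $y\in\ZZ^m$. For $P\in\ZZ[x]^m$ and $u\in\beta\ZZ$, define
\[
M_P(u)=\lim_{x\to u}\chi_{P(x)}.
\]
Limits of functions are taken weakly in $L^2(\nu)$ unless we say otherwise, and identities between functions hold almost everywhere.

\begin{theorem}[\ref{thm:B}, strong version]\label{thm:B-strong}
For every $d\geq1$ there is an ultrafilter $q$ containing $\SG_d(n_i)$ such that $M_p(q)\geq0$ for all $m$, all $\nu$, and all $p\in\ZZ[x]^m$ of degree at most $d$ with $p(0)=0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:B}, assuming Theorem \ref{thm:B-strong}]
Let $\nu$ be the spectral measure of $1_A$. It satisfies $\nu(\{0\})\geq\mu(A)^2$. Since $\chi_y(0)=1$,
\[
\lim_{n\to q}\mu\bigl(A\cap T^{p(n)}A\bigr)=\int M_p(q)\,d\nu\geq\nu(\{0\})\geq\mu(A)^2.\qedhere
\]
\end{proof}

If $d=1$, define $a$ and $b$ as in Section \ref{sec:CUBE}, with one track. Then $q=ab$ contains $\SG_1(n_i)$ and $M_p(q)=|M_p(b)|^2$. From now on $d\geq2$. We take $k=d$, and let $e,Y,z,r,q,f$ be as in the proof of Theorem \ref{thm:C-strong}. Note that $a$ and $r$ are non-principal.

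\subsection{Positivity of the cube}

\begin{lemma}\label{lem:positive}
For every $\kappa\in\ZZ^m$, the function $\psi_\kappa=\lim_{x\to Y}\chi_{x_1\cdots x_d\kappa}$ is non-negative.
\end{lemma}

\begin{proof}
Call $Z\in\beta(\ZZ^{d+1})$ \emph{positive} if, for every $B\in Z$ and $\e>0$, there is a finitely supported probability measure $\lambda$ on $B$ such that
\begin{enumerate}
\item all coordinates other than $x_1$ are constant on the support of $\lambda$;
\item for every $t\in\TT$, the number $\int\exp(2\pi ix_1t)\,d\lambda(x)$ is within $\e$ of $[0,1]$.
\end{enumerate}
The positive ultrafilters form a closed set. They also form a semigroup. Indeed, if $B\in ZZ'$, choose $\lambda$ on $\{x:B-x\in Z'\}$, and then choose $\lambda'$ on the intersection of the sets $B-x$ with $x$ in the support of $\lambda$. The convolution $\lambda*\lambda'$ is supported on $B$ and has the required properties, with $2\e$ in place of $\e$. Point masses show that every ultrafilter containing $\{x_1=0\}$ is positive.

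Next we show that $\iota_1(ba)$ is positive. If $B\in ba$, then for any $K$ we can choose $t_1,\dots,t_{2^K}$ successively so that $s_1(t_i)-s_1(t_j)\in B$ whenever $i<j$. Pick $l\in[K]$ at random, then a random dyadic interval $I\subseteq[2^K]$ of length $2^l$. Then pick $i$ in the left half and $j$ in the right half of $I$, independently. All choices are uniform. Given complex numbers $\zeta_1,\dots,\zeta_{2^K}$ of modulus one, write their averages over the two halves of $I$ as $A_I+\Delta_I$ and $A_I-\Delta_I$. By orthogonality of martingale differences, $\EE|\Delta_I|^2\leq1/K$. Hence
\[
\bigl|\EE\,\zeta_i\overline{\zeta_j}-\EE|A_I|^2\bigr|\leq3\,\EE|\Delta_I|\leq3K^{-1/2}.
\]
So the distribution of $\iota_1(s_1(t_i)-s_1(t_j))$ satisfies (1) and (2) when $K$ is large.

By \eqref{eq:X}, it follows that $\hat e$, $\Xi$ and all $\rho_\tau\Xi$ are positive. Hence so are all elements of $\cK$, and so is $Y$. Let $\varphi\in L^2(\nu)$ be non-negative, and take $\lambda$ as above on the set of those $x$ with $|\langle\chi_{x_1\cdots x_d\kappa}-\psi_\kappa,\varphi\rangle|<\e$. Averaging over $\lambda$ shows that $\langle\psi_\kappa,\varphi\rangle$ is within $\e+\e\norm{\varphi}_{L^1(\nu)}$ of $[0,\infty)$. Now let $\e\to0$.
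\end{proof}

\subsection{Polynomials of lower degree}

Write $P_n(x)=P(n+x)-P(n)$. Then
\begin{equation}\label{eq:product}
M_P(uv)=\lim_{n\to u}\chi_{P(n)}M_{P_n}(v).
\end{equation}
On the set where $|M_Q(u)|=1$, the limit defining $M_Q(u)$ converges in norm. Therefore
\begin{equation}\label{eq:rigid}
M_{P+Q}(u)=M_P(u)M_Q(u)\quad\text{on the set where }|M_Q(u)|=1 .
\end{equation}

Fix $p$ as in Theorem \ref{thm:B-strong}, put $C_n=p_n-p$, and let $V$ be the additive group generated by the $C_n$, $n\in\ZZ$. It is free of finite rank, and its elements have degree at most $d-1$ and vanish at $0$. It is preserved by $P\mapsto P_n$, because $(C_t)_n=C_{t+n}-C_n$. In a basis of $V$, the maps $n\mapsto C_n$ and $n\mapsto P_n$, for $P\in V$, are given by integer-valued polynomials.

By Lemma \ref{lem:phases}, $u\equiv u'$ implies $M_P(u)=M_P(u')$ for all $P\in V$. So Theorem \ref{thm:C-strong} and \eqref{eq:relations} give
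\begin{equation}\label{eq:low}
M_P(q)=M_P(f),\qquad M_P(rq)=M_P(r)\qquad(P\in V).
\end{equation}
The theorem of Bergelson, Furstenberg and McCutcheon \cite[Theorem 1.8]{BFM} states that, for a unitary action $U$ of $\ZZ^m$ and $P\in\ZZ[x]^m$ with $P(0)=0$, any weak $\IP$-limit of $U^{P(m_\alpha)}$ is an orthogonal projection. Together with Lemma \ref{lem:GG}, it shows that $M_P(f)$ takes only the values $0$ and $1$. By \eqref{eq:rigid}, the set $\{P\in V:M_P(q)(\theta)=1\}$ is a subgroup of $V$ for almost every $\theta$. There are countably many subgroups of $V$, so after restricting $\nu$ we may assume that this subgroup is a fixed group $W$. Thus
\begin{equation}\label{eq:W}
M_P(q)=1\quad(P\in W),\qquad M_P(q)=0\quad(P\in V\setminus W).
\end{equation}
As in \cite{BFM}, we distinguish two cases according to the index of $W$.

\subsection{The case of infinite index}

We show that $M_p(q)=0$. Let $\lambda\colon V\to\QQ$ be a non-zero homomorphism that vanishes on $W$. If $P\in V$ and $\lambda(P)\neq0$, then $n\mapsto\lambda(P_n)$ is a non-zero polynomial, so $P_n\notin W$ for all but finitely many $n$. By \eqref{eq:product}, \eqref{eq:low} and \eqref{eq:W},
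\begin{equation}\label{eq:orth}
M_P(r)=M_P(rq)=0\qquad(P\in V,\ \lambda(P)\neq0).
\end{equation}

Put $G_n=M_{p_n}(r)$. Let $J\subseteq\ZZ$ be a finite set on which $n\mapsto\lambda(C_n)$ is injective, and let $\Psi_x=\sum_{n\in J}\overline{G_n}\,\chi_{p_n(x)}$. Since $p_n-p_{n'}=C_n-C_{n'}$, the definition of $G_n$ and \eqref{eq:orth} give
\[
\lim_{x\to r}\int\Psi_x\,d\nu=\sum_{n\in J}\norm{G_n}_2^2=\lim_{x\to r}\norm{\Psi_x}_2^2 .
\]
By the Cauchy--Schwarz inequality, $\sum_{n\in J}\norm{G_n}_2^2\leq\nu(\TT^m)$. The polynomial $n\mapsto\lambda(C_n)$ is not constant, because $C_0=0$ and the $C_n$ generate $V$. So it is finite-to-one, and therefore $\norm{G_n}_2\to0$ as $|n|\to\infty$. Finally,
\[
M_p(q)=M_p(ar)=\lim_{n\to a}\chi_{p(n)}G_n=0 .
\]

\subsection{The case of finite index}

Choose $L\geq1$ with $LV\subseteq W$, and then $N\geq1$ such that $C_n-C_{n'}\in LV$ whenever $N$ divides $n-n'$. Let $\kappa\in\ZZ^m$ be $d!$ times the coefficient of $x^d$ in $p$. We will prove that
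\begin{equation}\label{eq:goal}
M_p(q)^2=M_p(q^2)=\psi_\kappa M_p(q).
\end{equation}
This implies that almost everywhere $M_p(q)$ equals either $0$ or $\psi_\kappa$. In view of Lemma \ref{lem:positive}, Theorem \ref{thm:B-strong} will follow.

\medskip\noindent\emph{Step 1: the first equality.} Every idempotent contains $N\ZZ$. The indicator function of $N\ZZ$ is $(d-1)$-dependent by Lemma \ref{lem:phases}, so $q$ contains $N\ZZ$ too. For $n\in N\ZZ$ we have $C_n\in W$, and hence $M_{p_n}(q)=M_p(q)$ by \eqref{eq:rigid}. Now \eqref{eq:product} gives $M_p(q^2)=M_p(q)^2$.

\medskip\noindent\emph{Step 2: $|M_P(r)|=1$ for all $P\in LV$.} We use induction on the degree, the case $P=0$ being clear. The polynomial $P_n-P$ lies in $LV$ and has smaller degree than $P$, so $|M_{P_n}(r)|=|M_P(r)|$ by \eqref{eq:rigid}. Thus $1=M_P(q)=\lim_{n\to a}\chi_{P(n)}M_{P_n}(r)$ is a weak limit of functions of modulus $|M_P(r)|\leq1$. This forces $|M_P(r)|=1$.

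\medskip\noindent\emph{Step 3: the second equality.} Put $F(n)=M_p(\delta_nr)$, so that $M_p(ur)=\lim_{n\to u}F(n)$ for every $u$. Fix $n\in\ZZ$. Since $d\geq2$, the vertices $\pi_\emptyset Y$ and $\pi_{\{j\}}Y$ all equal the idempotent $e$. Hence $Y$ contains $(N\ZZ)^{d+1}$. For $x$ in this set and $\omega\subseteq[d]$, let
\[
\Phi_\omega(x)=\lim_{y\to r}\chi_{p(n+\pi_\omega(x)+y)-p(n+y)} .
\]
As a polynomial in $y$, the subscript differs by a constant from $C_{n+\pi_\omega(x)}-C_n\in LV$. By Step 2, $|\Phi_\omega(x)|=1$ and the limit converges in norm. We may therefore multiply limits, and we obtain
\begin{equation}\label{eq:Phi}
F(n+\pi_\omega(x))=F(n)\Phi_\omega(x),\qquad\prod_{\omega\subseteq[d]}\Phi_\omega(x)^{(-1)^{d-|\omega|}}=\chi_{x_1\cdots x_d\kappa}.
\end{equation}
The second identity holds because the $d$-th difference of $p$ with steps $x_1,\dots,x_d$ is the constant $x_1\cdots x_d\kappa$.

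Let $\omega\neq[d]$. Since $\pi_\omega Y=e$ and $er=r$,
\[
\lim_{x\to Y}F(n+\pi_\omega(x))=M_p(\delta_ner)=F(n).
\]
By \eqref{eq:Phi} all these functions have the same norm as $F(n)$, so the convergence is in norm. Hence $\Phi_\omega(x)\to1$ in measure on the set where $F(n)\neq0$. Using \eqref{eq:Phi} again, we find that
\[
\lim_{x\to Y}\bigl\lVert F(n+\pi_{[d]}(x))-F(n)\chi_{x_1\cdots x_d\kappa}\bigr\rVert_2=0 .
\]
As $\pi_{[d]}Y=z$, this gives $M_p(\delta_nzr)=\psi_\kappa F(n)$. Finally let $n\to a$, and recall from \eqref{eq:relations} that $azr=q^2$. We obtain $M_p(q^2)=\psi_\kappa M_p(q)$. This proves \eqref{eq:goal}, and with it Theorem \ref{thm:B-strong}. \qed

\end{document}
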